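\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}
\def\ZZ{{\mathbb Z}}
\def\QQ{{\mathbb Q}}
\def\RR{{\mathbb R}}
\def\CC{{\mathbb C}}
\def\FF{{\mathbb F}}
\def\TT{{\mathcal T}}
\def\OO{{\mathcal O}}
\def\pp{{\mathfrak p}}
\def\qq{{\mathfrak q}}
\def\tr{\mathop{\mathrm{tr}}\nolimits}
\def\ord{\mathop{\mathrm{ord}}\nolimits}
\newenvironment{stmt}[1]{\par\medskip\noindent{\bf #1.}\ \itshape}{\par\medskip}
\newenvironment{note}[1]{\par\medskip\noindent{\bf #1.}\ }{\par\medskip}
\newenvironment{pf}[1][Proof]{\par\noindent{\bf #1.}\ }{\hfill$\Box$\par\medskip}

\begin{document}

\begin{center}
{\Large\bf The congruence subgroup problem for $SL_2$\\[2pt] beyond global fields}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We show that Serre's congruence subgroup theorem for $SL_2$ fails in every function field whose constant field is not algebraic over a finite field, whatever finite set of places is removed. At each composite level the principal congruence subgroup, modulo its unipotent matrices, has a free quotient of infinite rank.

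We then determine all integrally closed domains of finite type, over $\ZZ$ or over a field, for which Serre's theorem holds. For all the others $SL_2$ is SQ-universal.

The method also proves that a finitely generated Zariski dense subgroup of $SL_2$ over any field is SQ-universal unless its traces generate a global field.
\end{abstract}

\subsection*{Introduction}

Let $R$ be an integral domain, let $G=SL_2(R)$, and put
$$T(r)=\begin{bmatrix}1&r\\0&1\end{bmatrix},\qquad S(r)=\begin{bmatrix}1&0\\r&1\end{bmatrix}.$$
These matrices generate the subgroup $E_2(R)$. An ideal $\qq$ determines three normal subgroups of $G$,
$$NE_2(R,\qq)\leq U(\qq)\leq G(\qq).$$
Here $G(\qq)$ is the kernel of reduction modulo $\qq$, the group $U(\qq)$ is generated by the unipotent matrices in $G(\qq)$, and $NE_2(R,\qq)$ is the normal closure of the $T(r)$ with $r\in\qq$. The {\it level} of a subgroup is the largest $\qq$ for which it contains $NE_2(R,\qq)$.

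Mason and Schweizer [MS] developed the theory of congruence subgroups over an arbitrary Dedekind domain. In their first section they examine whether every subgroup of non-zero level is a congruence subgroup. By [MS, Corollary 1.4] this amounts to the vanishing of the groups
$$C(\qq)=G(\qq)/NE_2(R,\qq).$$
For $SL_n$ with $n\geq3$ over a Dedekind domain the corresponding quotient is the abelian group $SK_1(R,\qq)$ [BMS]. The basic question for $SL_2$ is therefore whether $C(\qq)$ is abelian. The classical answer is the following.

\begin{stmt}{Serre's Theorem [Se1, \S2]}
Let $R$ be the ring of $S$-integers of a global field, where $2\leq|S|<\infty$. Then $C(\qq)$ is finite cyclic for every $\qq\neq0$, and it is trivial in positive characteristic. Every non-central normal subgroup of $G$ has finite index.
\end{stmt}

The most familiar Dedekind domains not of arithmetic type are the rings of $S$-integers in function fields of one variable over an infinite field $k$. When $|S|=1$ the group $G$ acts on a tree, and non-congruence subgroups are plentiful; see [Se2] and [M1]. When $|S|\geq2$ it acts on a product of trees, just as in Serre's situation, but the quotient is poorly understood [W]. As far as we know, the question has been open even for $\QQ[t,t^{-1}]$ and $\CC[t,t^{-1}]$.

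We show that the answer is negative in a strong sense. Since the conclusion recurs, we give it a name.

\begin{note}{Condition F}
An ideal $\qq$ of $R$ satisfies Condition F if
\begin{itemize}
\item[(i)] $G(\qq)/U(\qq)$ has a non-abelian free quotient, and
\item[(ii)] every countable group embeds in $G(\qq)/M$ for some normal subgroup $M$ of $G$ with $U(\qq)\leq M\leq G(\qq)$.
\end{itemize}
\end{note}

Recall that a group is {\it SQ-universal} if every countable group embeds in one of its quotients. Condition F implies that $C(\qq)$ is non-abelian and that $G$ is SQ-universal. We call an ideal of a Dedekind domain {\it composite} if it is the product of two non-zero proper ideals.

\begin{stmt}{Theorem A}
Let $D$ be the ring of $S$-integers of a function field of one variable with constant field $k$, where $S$ is finite and non-empty.
\begin{itemize}
\item[a)] If $k$ is not algebraic over a finite field, then every composite ideal $\qq$ satisfies Condition F, and $G(\qq)/U(\qq)$ has a free quotient of infinite rank.
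\item[b)] If $k$ is algebraic over a finite field and $|S|\geq2$, then $C(\qq)$ is trivial for every $\qq$.
\item[c)] If $|S|=1$, then some ideal satisfies Condition F.
\end{itemize}
\end{stmt}

The main assertion is a). Part b) follows from Serre's Theorem, and the free quotients in c) are known. The word ``composite'' cannot be omitted, since $C((t))$ is trivial for $D=k[t]$ [MS, Remark 4.13 b)].

Our second result says that, among integrally closed domains of finite type, Serre's examples and their constant field extensions are the only ones.

\begin{stmt}{Theorem B}
Let $R$ be an integrally closed domain, not a field, which is finitely generated as a ring or as an algebra over a field. The following are equivalent.
\begin{itemize}
\item[(i)] $C(\qq)$ is abelian for every non-zero ideal $\qq$.
\item[(ii)] $SL_2(R)$ is not SQ-universal.
\item[(iii)] $R$ is the ring of $S$-integers, with $2\leq|S|<\infty$, of a number field or of a function field of one variable whose constant field is algebraic over a finite field.
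\end{itemize}
\end{stmt}

The phenomenon does not depend on the presence of unipotent matrices.

\begin{stmt}{Theorem C}
Let $F$ be any field and let $\Lambda$ be a finitely generated subgroup of $SL_2(F)$ which is not virtually solvable. Then either the traces of the elements of $\Lambda$ generate a global field, or $\Lambda$ is SQ-universal.
\end{stmt}

\begin{stmt}{Corollary D}
A finitely generated group with infinitely many conjugacy classes of Zariski dense representations in $SL_2(\CC)$ is SQ-universal.
\end{stmt}

The groups $SL_2(\ZZ[1/2])$ and $SL_2(\FF_p[t,t^{-1}])$ show that the first alternative in Theorem C is needed. By theorems of Bass [B] and of Culler and Shalen [CS], a group as in Corollary D splits as an amalgam or an HNN extension. A splitting alone says little about normal subgroups, as the same two examples show. The usual route to SQ-universality is acylindrical hyperbolicity [DGO], but our actions need not be acylindrical.

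The closest earlier results on free quotients concern polynomial rings and certain special Dedekind domains. They are due to Grunewald, Mennicke and Vaserstein [GMV], Krsti\'c and McCool [KM], and Mason [M2]. Bachmuth and Mochizuki [BM] and Abramenko [A1] used the tree of a prime element to study elementary generation. Valuations of the constant field were recently used for that purpose, over Laurent polynomial rings in two variables, by Ionin and Semidetnov [IS] and Abramenko [A2].

We also use a valuation that is non-trivial on the constants. The point is that an ideal of $D$ need not be dense for such a valuation, whereas for $|S|\geq2$ it is dense at each place of $S$. Commutators then produce loops in the quotient of the tree by $G(\qq)$. A field such as $\CC$ has no discrete valuation, so we work with $\RR$-trees.

Section 1 contains the group theory. In Section 2 we derive a criterion for Condition F. Theorems A and B are proved in Sections 3 and 4, and Theorem C and its corollary in Section 5. Our results concern subgroups of non-zero level. They do not determine the subgroups of finite index in $SL_2(R)$ itself.

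\subsection*{1. Counting directions in a tree}

In this section a group $\Lambda$ acts by isometries on an $\RR$-tree $X$ with a base point $o$, and $N$ is a normal subgroup of $\Lambda$.

A {\it direction} at $x\in X$ is a connected component of $X\setminus\{x\}$. It {\it separates} two points if it contains exactly one of them. In that case $x$ lies on the segment joining them.

\begin{note}{Definition}
A {\bf marking} is an $N$-invariant set $\Xi$ of directions such that, for all $x,y\in X$, the number of directions in $g\Xi$ that separate $x$ and $y$ is finite and bounded independently of $g\in\Lambda$.
\end{note}

For a marking $\Xi$ we put
$$\chi_\Xi(x,y)=\sum_{\xi\in\Xi}\bigl(1_\xi(y)-1_\xi(x)\bigr),$$
where $1_\xi$ is the characteristic function of $\xi$. This is $N$-invariant, and $\chi_\Xi(x,z)=\chi_\Xi(x,y)+\chi_\Xi(y,z)$. Hence $\chi_\Xi(n)=\chi_\Xi(o,no)$ defines a homomorphism $N\to\ZZ$ which does not depend on $o$. Moreover
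$$\chi_{g\Xi}(gng^{-1})=\chi_\Xi(n)\qquad(g\in\Lambda).$$

The next lemma takes the place of the homomorphism onto the fundamental group of the quotient graph in Bass--Serre theory.

\begin{stmt}{Lemma 1.1}
Let $\Xi_j$ $(j\in J)$ be disjoint markings such that any two points are separated by directions from only finitely many of them. Let $\Phi$ be the free group on letters $e_j$. Then there is a homomorphism $\varphi:N\to\Phi$ for which the exponent sum of $e_j$ is $\chi_{\Xi_j}$, and which kills every element of $N$ that has a fixed point.
\end{stmt}

\begin{pf}
Travel along the segment from $x$ to $y$. At each point $z$, first write $e_j^{-1}$ if some direction at $z$ contains $x$ and lies in $\Xi_j$. Then write $e_j$ if some direction at $z$ contains $y$ and lies in $\Xi_j$. The result is a finite word $W(x,y)\in\Phi$.

Clearly $W(y,x)=W(x,y)^{-1}$ and $W(nx,ny)=W(x,y)$ for $n\in N$. The identity $W(x,z)=W(x,y)W(y,z)$ is clear when $y\in[x,z]$. It follows in general by passing through the centre of the tripod spanned by $x,y,z$. So $\varphi(n)=W(o,no)$ is a homomorphism with the stated exponent sums. If $nx=x$, then
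$$\varphi(n)=W(o,x)W(nx,no)=W(o,x)W(x,o)=1.$$
\end{pf}

We need to pass from quotients of $N$ to quotients of $\Lambda$. For subgroups of finite index P.~M.~Neumann [N] did this by means of simple groups, and we adapt his device. SQ-universality has been obtained before for some non-acylindrical actions on simplicial trees; see [BK].

\begin{stmt}{Lemma 1.2}
Let $H_1,\dots,H_m$ be finitely generated subgroups of a free group $\Phi$ of finite rank, with $H_1$ non-abelian. Let $\Sigma$ be a group with two generators. Then there are a normal subgroup $\Phi'$ of finite index in $\Phi$ and a homomorphism $\psi:\Phi'\to\Sigma$ such that $\psi(H_1\cap\Phi')=\Sigma$, and such that each group $\psi(cH_ic^{-1}\cap\Phi')$, with $c\in\Phi$, is cyclic or equal to $\Sigma$.
\end{stmt}

\begin{pf}
Regard $\Phi$ as the fundamental group of a bouquet of circles. By M.~Hall's theorem [St], $H_i$ is the fundamental group of a connected subgraph of some finite based cover. Let $V$ be a finite regular cover dominating these $m$ covers, and put $\Phi'=\pi_1(V)$. Taking inverse images we see that $H_i\cap\Phi'$ is the fundamental group of a connected subgraph $Z_i$ of $V$. Up to conjugacy in $\Phi'$, each group $cH_ic^{-1}\cap\Phi'$ is the fundamental group of a translate of $Z_i$.

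The graph $Z_1$ has two edges outside a maximal tree. Define $\psi$ by sending these edges to the two generators of $\Sigma$ and all other edges of $V$ to $1$. Let $Z$ be any connected subgraph of $V$. If $Z$ contains both edges and stays connected when they are removed, then $\pi_1(Z)$ maps onto $\Sigma$. Otherwise, collapsing all other edges of $Z$ leaves a graph with cyclic fundamental group, so the image is cyclic.
\end{pf}

\begin{stmt}{Theorem 1.3}
Suppose that there are disjoint markings $\Xi_1,\Xi_2$ for which $\chi_{\Xi_1}$ and $\chi_{\Xi_2}$ are linearly independent on $N$. Let $Q$ be a countable group. Then $Q$ embeds in $N/M$ for some normal subgroup $M$ of $\Lambda$ which lies in $N$ and contains every element of $N$ that has a fixed point.
\end{stmt}

\begin{pf}
By [Sch], $Q$ embeds in an infinite simple group $\Sigma$ with two generators. Let $\varphi:N\to\Phi$ be given by Lemma 1.1, with $\Phi$ of rank $2$. Choose a subgroup $H=\langle\gamma_1,\gamma_2\rangle$ of $N$ on which $\chi_{\Xi_1}$ and $\chi_{\Xi_2}$ are independent. Then $\varphi(H)$ is not cyclic, so it is non-abelian.

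For $g\in\Lambda$ and $h\in H$ we have
$$\varphi(ghg^{-1})=W(o,go)\,W(go,gho)\,W(o,go)^{-1}.$$
By the definition of a marking, the words $W(go,g\gamma_io)$ have length bounded independently of $g$. So the homomorphisms $h\mapsto W(go,gho)$ form a finite set $\varphi_1,\dots,\varphi_m$, where $\varphi_1=\varphi|_H$.

Apply Lemma 1.2 to the groups $H_i=\varphi_i(H)$. Let $\Theta$ be the intersection of the finitely many conjugates of $\ker\psi$ in $\Phi$, and put
$$M=\{n\in N:\ \varphi(gng^{-1})\in\Theta\ \text{ for all }g\in\Lambda\}.$$
This is normal in $\Lambda$ and contains the elements of $N$ with a fixed point.

The subgroup $H'=\bigcap_i\varphi_i^{-1}(\Phi')$ has finite index in $H$, and $H'\cap M$ is the common kernel of the finitely many homomorphisms
$$H'\longrightarrow\Sigma,\qquad h\longmapsto\psi(c\varphi_i(h)c^{-1}),$$
where $c$ runs through coset representatives of $\Phi'$. Since $\Sigma$ has no proper subgroup of finite index, each of these is surjective or has cyclic image, and at least one is surjective. Therefore the commutator subgroup of $H'/(H'\cap M)$ is a subdirect product of a finite, non-zero number of copies of $\Sigma$. A subdirect product of finitely many non-abelian simple groups is isomorphic to the direct product of some of them. So $N/M$ contains $\Sigma$.
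\end{pf}

\subsection*{2. Free quotients of congruence subgroups}

All absolute values will be non-archimedean. Let $F$ be a field with an absolute value. Its Bruhat--Tits tree $\TT(F)$ is the $\RR$-tree of homothety classes of those norms on $F^2$ that admit an orthogonal basis [P]. For a discrete absolute value it is the simplicial tree of [Se2].

Let $p(r)$, for $r\in\RR$, be the class of the norm $\max(e^{-r}|x|,e^r|y|)$. The lines $gp(\RR)$ with $g\in SL_2(F)$ cover $\TT(F)$. With a suitable normalization the distance is the logarithm of an operator norm:
\begin{equation}
d(gp(r),p(s))=\log\max\{e^{r-s}|g_{11}|,\ e^{-r-s}|g_{12}|,\ e^{r+s}|g_{21}|,\ e^{s-r}|g_{22}|\}.
\end{equation}
In particular $T(a)$ fixes $p(r)$, and $S(a)$ fixes $p(-r)$, for all large $r$. So a unipotent matrix has a fixed point, and it then has one in every invariant subtree. A matrix with $|\tr g|>1$ has none.

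For a subring $A$ of $F$ we call the lines $gp(\RR)$ with $g\in E_2(A)$ the {\it $A$-lines}. We denote their union by $X(A)$.

\begin{stmt}{Lemma 2.1}
$X(A)$ is a subtree. Each of its segments is a finite union of segments contained in $A$-lines.
\end{stmt}

\begin{pf}
The line $gp(\RR)$ meets both $gT(a)p(\RR)$ and $gS(a)p(\RR)$. So any two points of $X(A)$ are joined by a path within finitely many $A$-lines. In a tree such a path contains the segment between the two points.
\end{pf}

Now let $I$ be an ideal of $A$, and put
$$\|a\|=\inf\{|a'|:\ a'\equiv a \bmod I\}\qquad(a\in A).$$
We call a direction {\it standard} if it separates two points of $p(\RR)$.

\begin{stmt}{Lemma 2.2}
Suppose that $\|1\|=1$. Let $g\in SL_2(A)$ be congruent modulo $I$ to $\left[\begin{smallmatrix}1&\alpha\\ \beta&1\end{smallmatrix}\right]$. If $g$ maps a standard direction $\eta$ to a standard direction $\eta'$, then $\eta=\eta'$. If this is a direction at $p(0)$, then $\|\alpha\|\leq1$ and $\|\beta\|\leq1$.
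\end{stmt}

\begin{pf}
The diagonal entries of $g$ have absolute value at least $1$. So, by (1), $gp(r)=p(s)$ forces $r=s$. Apply this to the points of a short initial segment of $\eta$ in $p(\RR)$ to obtain the first claim. If $g$ fixes $p(0)$, then all its entries have absolute value at most $1$, which gives the second.
\end{pf}

\begin{stmt}{Theorem 2.3}
Suppose that $\|1\|=1$, and that either the absolute value is discrete or $SL_2(A)=E_2(A)$. Let $R\to A$ be a ring homomorphism which maps the ideal $\qq$ into $I$. Let $b$ and $a_0=0,a_1,a_2,\dots$ be elements of $R$ such that
$$a_jb\in\qq,\qquad\|b\|>1,\qquad\|a_i-a_j\|>1\quad(i\neq j).$$
Assume that the sequence either ends with $a_2$ or is infinite with $\|a_j\|\to\infty$. Then $\qq$ satisfies Condition F. In the second case $G(\qq)/U(\qq)$ has a free quotient of infinite rank.
\end{stmt}

\begin{pf}
Let $X=\TT(F)$ if the absolute value is discrete, and $X=X(A)$ otherwise. In both cases $SL_2(A)$ acts on $X$. Let $\Gamma$ be the kernel of $SL_2(A)\to SL_2(A/I)$, let $\xi$ be the direction at $p(0)$ which contains $p(-1)$, and put
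$$\Xi_j=\Gamma\,T(a_j)\xi\qquad(j\geq1).$$
These sets are disjoint by Lemma 2.2. We use Section 1 with $\Lambda=G$, $N=G(\qq)$ and $o=p(0)$.

First, each $\Xi_j$ is a marking. In the discrete case (1) shows that distinct points of the orbit $SL_2(A)o$ are uniformly far apart, and this suffices. In the other case every translate of $\Xi_j$ is a $\Gamma$-orbit. By Lemma 2.2 a $\Gamma$-orbit contains at most one direction separating points of a given $A$-line. Now Lemma 2.1 gives the required bound.

By (1), the points of $\Gamma\,T(a_j)o$ have distance at least $\log\|a_j\|$ from $o$. So the finiteness hypothesis of Lemma 1.1 holds.

Since $a_ib\in\qq$, the commutator
$$\gamma_i=T(a_i)S(b)T(-a_i)S(-b)$$
lies in $G(\qq)$. We claim that
\begin{equation}
\chi_{\Xi_j}(\gamma_i)=\delta_{ij}\qquad(i,j\geq1).
\end{equation}
Choose $r>0$ so large that $T(a_i)$ fixes $p(r)$ and $S(b)$ fixes $p(-r)$. Then $p(-r)$ is joined to $\gamma_ip(-r)$ by the four segments $h[p(-r),p(r)]$, traversed alternately forwards and backwards, where
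$$h=1,\quad T(a_i),\quad T(a_i)S(b),\quad T(a_i)S(b)T(-a_i).$$
Modulo $I$ these four matrices are $\left[\begin{smallmatrix}1&\alpha\\ \beta&1\end{smallmatrix}\right]$ with
$$(\alpha,\beta)=(0,0),\quad(a_i,0),\quad(a_i,b),\quad(0,b).$$
A direction separating the ends of such a segment is $h\eta$ with $\eta$ standard. If it lies in $\Xi_j$, then $\eta$ is mapped to $\xi$ by a matrix congruent to
$$T(-a_j)h\equiv\begin{bmatrix}1&\alpha-a_j\\ \beta&1\end{bmatrix}\pmod I.$$
By Lemma 2.2 we have $\eta=\xi$, $\|\alpha-a_j\|\leq1$ and $\|\beta\|\leq1$. This happens only on the second segment, and only for $i=j$. There the direction $T(a_j)\xi$ contributes $+1$. This proves (2).

The homomorphism of Lemma 1.1 kills $U(\qq)$. Its image is free, and by (2) its rank is at least the number of markings. Part (ii) of Condition F follows from (2) and Theorem 1.3.
\end{pf}

\begin{note}{Example 2.4}
Let $R=A=\QQ[t,t^{-1}]$, and let $|f|$ be the largest $2$-adic absolute value of a coefficient of $f$. Take $\qq=I=((t-1)^2)$. The numbers $f(1)$ and $f'(1)$ depend only on $f$ modulo $I$, and they have absolute value at most $|f|$. Hence $\|1\|=1$, and $\|c(t-1)\|=|c|$ for $c\in\QQ$. Theorem 2.3 applies with $a_j=2^{-j}(t-1)$ for $j\geq1$ and $b=a_1$. In particular no non-trivial power of the commutator of $T((t-1)/2)$ and $S((t-1)/2)$ is a product of unipotent matrices from $G(\qq)$.
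\end{note}

\begin{note}{Remarks 2.5}
\begin{itemize}
\item[a)] Let $R$ be a Dedekind domain and let $\qq$ satisfy Condition F. The subgroups $M\neq G(\qq)$ that it provides are non-congruence subgroups by [MS, Corollary 1.4]. Yet all their cusp amplitudes and quasi-amplitudes, in the sense of [MS], are equal to $\qq$. The free quotient also gives non-congruence subgroups of level $\qq$ and of every finite index greater than $1$ in $G(\qq)$.
\item[b)] In the situation of Theorem 2.3, suppose that $\gamma\in G(\qq)$ is a product of $\ell$ elementary matrices. Then $o$ is joined to $\gamma o$ through $\ell+1$ $A$-lines, so $|\chi_{\Xi_1}(\gamma)|\leq\ell+1$. Taking powers of $\gamma_1$ we see that $E_2(R)$ is not boundedly generated by elementary matrices.
\end{itemize}
\end{note}

\subsection*{3. Function fields}

Let $D$, $S$ and $k$ be as in Theorem A, and let $L$ be the quotient field of $D$. We place $D$ in a Euclidean domain to which Theorem 2.3 applies.

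\begin{stmt}{Lemma 3.1}
Suppose that $k$ is not algebraic over a finite field, and let $\pp_1\neq\pp_2$ be maximal ideals of $D$. Then there are a field $K\supseteq k$, a Euclidean domain $A$ containing $D$ and $K$, an absolute value on the quotient field of $A$ which is non-trivial on $k$, and $K$-embeddings $\epsilon_1,\epsilon_2:A\to K[[u]]$ with the following properties.
\begin{itemize}
\item[(i)] On $D$ the order of vanishing of $\epsilon_i(f)$ is a positive multiple of $\ord_{\pp_i}(f)$, with a factor independent of $f$.
\item[(ii)] Every coefficient of $\epsilon_i(f)$ has absolute value at most $|f|$.
\end{itemize}
\end{stmt}

\begin{pf}
{\it A plane model.} Let $\bar k$ be an algebraic closure of $k$, and let $x_i$ be a place of the compositum $L\bar k$ above $\pp_i$. Put $y_1=0$ and $y_2=1$. By weak approximation there is $y\in L\bar k$ which has a pole at every place above $S$, and such that $y-y_i$ has a simple zero at $x_i$. Then $D$ lies in the integral closure $B$ of $\bar k[y]$ in $L\bar k$.

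Choose $v\in B$ with value $1$ at $x_1,x_2$ and value $0$ at the other zeros of $y(y-1)$. Let $P(y,V)$ be the characteristic polynomial of $v$ over $\bar k(y)$, of degree $d$ in $V$. Then
\begin{equation}
P(y_i,V)=(V-1)V^{d-1}\qquad(i=1,2).
\end{equation}
As $P$ is a power of an irreducible polynomial, (3) shows that it is irreducible. Thus $L\bar k=\bar k(y,v)$.

{\it The absolute value.} By the Bertini--Noether theorem [FJ, Proposition 9.4.3] there is a finitely generated subring $O$ of $\bar k$, containing the coefficients of $P$, such that $P$ stays absolutely irreducible under every homomorphism from $O$ to a field. By the hypothesis on $k$ we may take $O$ infinite, so that it is not a field. Its localization at a maximal ideal is then dominated by a discrete valuation ring. Extend the corresponding absolute value to $\bar k$. It is at most $1$ on $O$, and it is non-trivial on $k$ because $\bar k/k$ is algebraic.

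Let $K$ be the completion of $\bar k$, with valuation ring $\OO$ and residue field $\kappa$. It is algebraically closed. On $K[y,v]=K[y,V]/(P)$ put
$$\Bigl|\sum_{i\geq0,\ 0\leq j<d}c_{ij}y^iv^j\Bigr|=\max|c_{ij}|.$$
This is multiplicative because $\kappa[y,V]/(P)$ is a domain. So it extends to an absolute value on the quotient field $F$ of $K[y,v]$.

{\it The ring.} By (3) and Hensel's lemma there are $v_i\in\OO[[u]]$ with $v_i(0)=1$ and $P(y_i+u,v_i(u))=0$. Put
$$\Omega=\{(y_i+u,\,v_i(u)):\ i=1,2,\ \ u\in K,\ |u|<1\}.$$
On $\Omega$ the derivative $\partial P/\partial V$ has absolute value $1$. So $\Omega$ consists of smooth points of the curve $P=0$, at each of which $y$ is a local coordinate. Moreover $y$ is injective on $\Omega$. Let $A$ be the ring of functions in $F$ with no pole in $\Omega$. It contains $D$, since $D$ is integral over $K[y]$. Let $\epsilon_i$ be the expansion at $x_i$ in powers of $u=y-y_i$. Then (i) holds.

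For $0\neq g\in A$ let $\delta(g)$ be the number of zeros of $g$ in $\Omega$, counted with multiplicity. Given $f\in A$, interpolation at these zeros yields $r\in K[y]$ of degree less than $\delta(g)$ with $(f-r)/g\in A$. Either $r=0$ or $\delta(r)\leq\deg r<\delta(g)$. So $A$ is Euclidean.

{\it Proof of (ii).} After scaling we may assume that $f=g/h$ with $g,h\in K[y,v]$ and $|g|=|h|=1$. The map $\kappa[y,V]/(P)\to\kappa[[u]]$ induced by $\epsilon_i$ is injective, because its source is a domain of dimension one and its image has infinite dimension over $\kappa$. So $\epsilon_i(g)$ and $\epsilon_i(h)$ are elements of $\OO[[u]]$ with non-zero reductions. By Weierstrass preparation each is a unit of $\OO[[u]]$ times a monic polynomial whose roots lie in the disc $|u|<1$. Since $f$ has no pole in $\Omega$, the second polynomial divides the first. Hence $\epsilon_i(f)\in\OO[[u]]$.
\end{pf}

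\begin{pf}[Proof of Theorem A]
a) Write $\qq=\qq_1\qq_2$ with proper ideals $\qq_1,\qq_2$, and choose $a\in\qq_1\setminus\qq$ and $b\in\qq_2\setminus\qq$. Each of $a,b$ has smaller order than $\qq$ at some prime. Choose $\pp_1\neq\pp_2$ so as to include such a prime for $a$ and one for $b$. Apply Lemma 3.1, and put $I=\qq A$. Since $A$ is Euclidean, $SL_2(A)=E_2(A)$.

For the appropriate $i$, the first non-zero coefficient of $\epsilon_i(a)$ does not change when an element of $I$ is added to $a$. So $\|a\|>0$ by property (ii). In the same way $\|b\|>0$ and $\|1\|=1$. Choose $c\in k$ such that $|c|$, $|c|\,\|a\|$ and $|c|\,\|b\|$ all exceed $1$. Put $a_0=0$ and $a_j=c^ja$ for $j\geq1$. Then $\|a_i-a_j\|=|c|^i\|a\|$ for $i>j$. So Theorem 2.3 applies to this sequence and the element $cb$.

b) Choose $t\in D$ whose poles are exactly the places in $S$. Since $k$ is algebraic over $\FF_p$, the ring $D$ is the integral closure of $\FF_p[t]$ in $L$. Let $L'$ be a finitely generated subfield of $L$ which contains $t$ and on which two places of $S$ remain distinct. Then $L'$ is a global field, and $D'=D\cap L'$ is its ring of $S'$-integers, where $S'$ is the set of poles of $t$. Thus $2\leq|S'|<\infty$.

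Every $g\neq1$ in $G(\qq)$ has its entries in such a ring $D'$. By Serre's Theorem it lies in $NE_2(D',\qq\cap D')$, and hence in $NE_2(D,\qq)$.

c) Take $A=D$ with the discrete absolute value of the place in $S$. Non-zero constants have absolute value $1$, and non-constant elements of $D$ have larger absolute value. Choose a non-constant $t\in D$ and put $\qq=I=(t^3)$. Then $\|1\|=1$. None of $t$, $t^2$, $t-t^2$ is congruent to a constant modulo $I$. So Theorem 2.3 applies with $a_1=t$ and $a_2=b=t^2$.
\end{pf}

\subsection*{4. Domains of finite type}

For a domain $O$ we give $O((z))=O[[z]][z^{-1}]$ the discrete absolute value $|f|=e^{-\ord_zf}$. The {\it leading coefficient} of $f$ is its first non-zero coefficient. The following is Eisenstein's theorem. We recall the proof because we need it in every characteristic.

\begin{stmt}{Lemma 4.1}
Let $k$ be a field and $L$ a finite extension of $k(t)$. There is a $k$-embedding of $L$ in $\bar k((z))$ with $|t|>1$, such that the coefficients of each element of $L$ lie in a finitely generated subring of $\bar k$.
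\end{stmt}

\begin{pf}
Expand in a uniformizer $z$ at a pole of $t$ in $L\bar k$. Then $L\bar k$ is separable over $\bar k(z)$. It suffices to treat an element $f$ of $L\bar k$ which is a power series. It is a simple root of a polynomial $P(z,V)$ over $\bar k$. Let $m$ be the order of $(\partial P/\partial V)(z,f)$, and write $f=f_0+z^{m+1}f_1$, where $f_0$ is a polynomial and $f_1(0)=0$. Expanding $P(z,f)=0$ about $f_0$ and dividing by $z^{2m+1}$ gives an equation $f_1=zQ(z,f_1)$ with a polynomial $Q$ over $\bar k$. By recursion the coefficients of $f_1$ lie in the ring generated by those of $Q$.
\end{pf}

\begin{stmt}{Theorem 4.2}
Let $R$ be a domain of Krull dimension at least $2$ which is finitely generated as a ring or as an algebra over a field. Then some principal ideal $\qq$ satisfies Condition F, and $G(\qq)/U(\qq)$ has a free quotient of infinite rank.
\end{stmt}

\begin{pf}
The ring $R$ is finitely generated, but not algebraic, over a subring $R_0$ which is $\ZZ$ or a polynomial ring in one variable over a field. Let $k$ be the quotient field of $R_0$, and let $t\in R$ be transcendental over $k$. Reducing the $k(t)$-algebra generated by $R$ modulo a maximal ideal, we map $R$ to a finite extension of $k(t)$.

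By Lemma 4.1 we obtain an $R_0$-homomorphism $R\to A=O((z))$, where $O\subseteq\bar k$ is a finitely generated $R_0$-algebra and $|t|>1$. We may assume that the leading coefficient of $t$ is a unit of $O$. Since $O$ is integral over $R_0[1/c]$ after inverting a suitable $c\neq0$, some prime element $\pi$ of $R_0$ is not a unit of $O$.

Put $\qq=\pi^2R$ and $I=\pi^2A$. If the leading coefficient of $f$ does not lie in $\pi^2O$, then $\|f\|=|f|$. So Theorem 2.3 applies with $a_j=\pi t^j$ for $j\geq1$ and $b=\pi t$.
\end{pf}

\begin{pf}[Proof of Theorem B]
Assume (iii). Then (i) follows from Serre's Theorem and Theorem A b). As in the proof of the latter, $G$ is a directed union of groups to which Serre's Theorem applies. So its quotient by a non-central normal subgroup is locally finite. Its quotient by a central subgroup is linear. Finitely generated linear groups are residually finite, so no quotient of $G$ contains an infinite finitely generated simple group. This proves (ii).

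Now assume that (iii) fails. We show that (i) and (ii) both fail. In dimension at least $2$ this is Theorem 4.2. In dimension $1$ the ring $R$ is a ring of $S$-integers with $S$ finite, and the function field case is covered by Theorem A a) and c).

There remain $\ZZ$ and the rings of integers of imaginary quadratic fields. For these $G$ has a subgroup of finite index with a non-abelian free quotient. This is classical for $\ZZ$ and is proved in [GS] for the others. So $G$ is SQ-universal by [N], and it has a finite quotient with the alternating group $A_7$ as a composition factor. The kernel of that quotient map has non-zero level $\qq$ by [MS, Proposition 1.8]. All non-abelian composition factors of $SL_2(R/\qq)$ are groups $PSL_2$ over finite fields, and $A_7$ is not of this form. Hence $C(\qq)$ is not abelian.
\end{pf}

\subsection*{5. Finitely generated subgroups of $SL_2$}

For a general subgroup we need a substitute for the matrices $T(a)$ and $S(b)$. It is provided by elements that become trivial under two different specializations.

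\begin{stmt}{Proposition 5.1}
Let $\Lambda$ act by isometries on $\RR$-trees $X,X_1,X_2$. Let $f_i:X\to X_i$ be equivariant maps such that every segment of $X$ is a finite union of segments on which both $f_i$ are isometric. Suppose that
\begin{itemize}
\item[(i)] some $n\in\Lambda$ acts trivially on $X_1$ and has no fixed point in $X_2$;
\item[(ii)] some $m\in\Lambda$ acts trivially on $X_2$ and has no fixed point in $X_1$.
\end{itemize}
Then $\Lambda$ is SQ-universal.
\end{stmt}

\begin{pf}
Let $N$ be the kernel of the action on $X_1\times X_2$. The maps $f_i$ do not increase distances. They induce maps on directions, by applying them to short initial segments. For directions $\xi_i$ in $X_i$ let $\Xi(\xi_1,\xi_2)$ be the set of directions in $X$ with images $\xi_1$ and $\xi_2$. It contains at most one direction separating the ends of a segment on which $f_1$ is isometric. Since $g\Xi(\xi_1,\xi_2)=\Xi(g\xi_1,g\xi_2)$, it is a marking.

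Fix $o\in X$, and put $o_i=f_i(o)$ and $\rho=\max\{d(o,no),d(o,mo)\}$. An isometry of an $\RR$-tree without fixed points translates along an axis. Let $\xi_2$ be the forward direction at a point $y_2$ of the axis of $n$ in $X_2$. Choose $j>0$ so large that $n^jo_2\in\xi_2$ and $n^{-j}o_2\notin\xi_2$, and that both points have distance more than $\rho$ from $y_2$.

For all $x,y\in X$ we have
$$\sum_{\xi_1}\chi_{\Xi(\xi_1,\xi_2)}(x,y)=1_{\xi_2}(f_2y)-1_{\xi_2}(f_2x),$$
with finitely many non-zero terms. Indeed both sides are additive, and they agree on segments on which $f_2$ is isometric. So there is a direction $\xi_1$, at a point $y_1$ say, such that $\Xi=\Xi(\xi_1,\xi_2)$ satisfies
$$c:=\chi_\Xi(n^{-j}o,n^jo)\neq0.$$
Choose $l>0$ with $d(m^lo_1,y_1)>\rho$, and put $\gamma=n^jm^ln^{-2j}m^{-l}n^j$. This element lies in $N$. Join $n^{-j}o$ to its image under $\gamma$ through the points
$$n^{-j}o,\quad n^jo,\quad n^jm^lo,\quad n^jm^ln^{-2j}o,\quad n^jm^ln^{-2j}m^{-l}o,$$
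using one translate of $[o,no]$ or $[o,mo]$ for each letter. The first of the four stages contributes $c$ to $\chi_\Xi$. Under $f_2$ the second and fourth stay within distance $\rho$ of $n^jo_2$ and $n^{-j}o_2$ respectively, so they miss $y_2$. Under $f_1$ the third stays within distance $\rho$ of $m^lo_1$, so it misses $y_1$. Hence $\chi_\Xi(\gamma)=c$.

For $i\neq0$ the marking $n^i\Xi=\Xi(\xi_1,n^i\xi_2)$ is disjoint from $\Xi$. For large $i$ the points $n^{\pm i}y_2$ lie outside $f_2[o,\gamma o]$, so that $\chi_{n^{\pm i}\Xi}(\gamma)=0$. The pair $(\chi_\Xi,\chi_{n^i\Xi})$ then takes the value $(c,0)$ on $\gamma$ and $(0,c)$ on $n^i\gamma n^{-i}$. Now apply Theorem 1.3.
\end{pf}

\begin{stmt}{Lemma 5.2}
Let $O$ be a Noetherian domain and $A=O((z))$. Let $w\in O[[z]]$ have a constant term which is neither zero nor a unit. Then there is a homomorphism $\sigma$ from $A$ to a field $F'$ with an absolute value such that
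\begin{itemize}
\item[(i)] $\sigma(w)=0$;
\item[(ii)] $|\sigma(a)|\leq|a|$ for all $a\in A$, with equality if the leading coefficient of $a$ is a unit of $O$.
\end{itemize}
It induces an $E_2(A)$-equivariant map $X(A)\to\TT(F')$ which is isometric on every $A$-line.
\end{stmt}

\begin{pf}
Let $\mathfrak M$ be a prime of $O[[z]]$ minimal over $(w,z)$. It strictly contains the prime $(z)$, so its height is at least $2$. Let $\mathfrak P\subseteq\mathfrak M$ be a prime minimal over $(w)$. Its height is $1$, so $\mathfrak P\neq\mathfrak M$ and therefore $z\notin\mathfrak P$.

The localization of $O[[z]]/\mathfrak P$ at $\mathfrak M$ is dominated by a discrete valuation ring of its quotient field $F'$. Normalize the absolute value so that the image of $z$ has absolute value $e^{-1}$. The quotient map extends to $\sigma:A\to F'$. It sends $O[[z]]$ into the valuation ring, and hence units to units. This gives (i) and (ii).

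Finally send $gp(r)$ to $\sigma(g)p(r)$. By (1) and (ii) this does not increase distances, so it is well defined. The remaining properties are clear.
\end{pf}

Define polynomials by $\Psi_0=0$, $\Psi_1=1$ and $\Psi_{j+1}(Y)=Y\Psi_j(Y)-\Psi_{j-1}(Y)$. Then
$$(\lambda-\lambda^{-1})\Psi_j(\lambda+\lambda^{-1})=\lambda^j-\lambda^{-j},$$
and for $g\in SL_2$ the Cayley--Hamilton theorem gives
\begin{equation}
g^j=\Psi_j(\tr g)\,g-\Psi_{j-1}(\tr g)\,I_2.
\end{equation}

\begin{stmt}{Lemma 5.3}
Let $O$ be a finitely generated domain and $\tau\in O$. In characteristic $0$ assume that $\tau=2$, or that $\tau=\lambda+\lambda^{-1}$ where $\lambda$ is not a root of unity. In characteristic $p$ assume that $\tau$ is transcendental over $\FF_p$. Then for all but finitely many primes $\ell$ the element $\Psi_\ell(\tau)$ is neither zero nor a unit of $O$.
\end{stmt}

\begin{pf}
In every case $\Psi_\ell(\tau)\neq0$. We have $\Psi_\ell(2)=\ell$, and only finitely many primes are invertible in a finitely generated domain of characteristic $0$.

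In the second case suppose that $\Psi_\ell(\tau)$ is a unit. Then $\lambda^{2\ell}$ and $1-\lambda^{2\ell}$ are units of $O[\lambda,(\lambda^2-1)^{-1}]$. By Lang's theorem [L] the equation $x+y=1$ has only finitely many solutions in units of a finitely generated domain of characteristic $0$. This leaves finitely many $\ell$.

In characteristic $p$, Chevalley's theorem shows that all but finitely many maximal ideals of $\FF_p[\tau]$ lie under a prime of $O$. The claim follows because the $\Psi_\ell$, for odd primes $\ell\neq p$, are non-constant and pairwise coprime over $\FF_p$.
\end{pf}

\begin{pf}[Proof of Theorem C]
We may assume that $F$ is finitely generated. Since $\Lambda$ is not virtually solvable, it is Zariski dense in $SL_2$. In particular it has infinitely many traces. Suppose that they do not generate a global field.

{\it Step 1: a place at infinity.} In characteristic $0$ some $h\in\Lambda$ has a transcendental trace $t$. In characteristic $p$ there are $h,g\in\Lambda$ with algebraically independent traces $t$ and $\tau$. Complete these to a transcendence basis of $F$ over its prime field, and let $k$ be the field generated by the members of the basis other than $t$. Then $F$ is finite over $k(t)$. Embed it in $\bar k((z))$ as in Lemma 4.1.

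{\it Step 2: the element $g$.} In characteristic $p$ we have already chosen $g$, and its trace $\tau$ lies in $k$.

In characteristic $0$ suppose first that every element of infinite order has a trace of absolute value greater than $1$. By Selberg's lemma $\Lambda$ has a torsion-free subgroup of finite index. This acts freely on a simplicial tree, so it is a non-abelian free group. Then $\Lambda$ is SQ-universal by [N].

Otherwise there is $g\in\Lambda$ of infinite order with $\tr g\in\bar k[[z]]$. Let $\tau=\lambda+\lambda^{-1}$ be the constant term of $\tr g$. If $\lambda$ is a root of unity, we replace $g$ by a power to obtain $\tau=2$.

Thus in every characteristic $g$ is not scalar, $\tr g$ is a power series, and its constant term $\tau$ is as in Lemma 5.3.

{\it Step 3: two specializations.} By Zariski density $h$ has three conjugates $h_1,h_2,h_3$ in $\Lambda$, no two of which share an eigenline over an algebraic closure. Equivalently $\tr[h_i,h_j]\neq2$ for $i\neq j$.

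Write the generators of $\Lambda$ as products of elementary matrices over $F$. By Lemma 4.1 there is a finitely generated ring $O\subseteq\bar k$ such that $\Lambda\leq E_2(A)$, where $A=O((z))$. We enlarge $O$ so that the following elements have units as leading coefficients: the trace $t$, the elements $\tr[h_i,h_j]-2$ for $i\neq j$, and one non-zero element among $g_{12}$, $g_{21}$, $g_{11}-g_{22}$.

By Lemma 5.3 there are distinct primes $\ell_1,\ell_2$ such that Lemma 5.2 applies to $w=\Psi_{\ell_s}(\tr g)$ for $s=1,2$. We obtain homomorphisms $\sigma_s:A\to F_s$ and maps $f_s:X(A)\to\TT(F_s)$. By Lemma 2.1 these maps are as required in Proposition 5.1.

By the choice of $O$, the matrix $\sigma_s(g)$ is not scalar. By (4) its $\ell_s$-th power is scalar. So it has order exactly $\ell_s$ in $PSL_2(F_s)$. Again by the choice of $O$, the three matrices $\sigma_s(h_i)$ have traces of absolute value greater than $1$, and no two of them share an eigenline.

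{\it Step 4: the elements $n$ and $m$.} The matrix $g'=\sigma_2(g^{\ell_1})$ is not scalar, so it has at most two eigenlines. Hence it shares none with $\sigma_2(h_i)$, for some $i$. Over an algebraic closure of $F_2$, with an extension of the absolute value, choose a basis in which $\sigma_2(h_i)$ is diagonal with entries $\mu,\mu^{-1}$, where $|\mu|>1$. In this basis $g'_{12}g'_{21}\neq0$, and
$$\tr[g',\sigma_2(h_i)^r]=2-g'_{12}g'_{21}(\mu^r-\mu^{-r})^2.$$
For large $r$ this has absolute value greater than $1$. Then $n=[g^{\ell_1},h_i^r]$ has no fixed point in $\TT(F_2)$, while $\sigma_1(n)=I_2$. Exchanging the roles of $\sigma_1$ and $\sigma_2$ gives $m$. By Proposition 5.1 the group $\Lambda$ is SQ-universal.
\end{pf}

\begin{pf}[Proof of Corollary D]
The variety of representations in $SL_2(\CC)$ has finitely many irreducible components, all defined over $\overline\QQ$. One of them, $V$, contains infinitely many pairwise non-conjugate Zariski dense representations. Irreducible representations with the same character are conjugate, so some trace function is not constant on $V$.

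Consider the tautological representation over $\overline\QQ[V]$. Its image has a transcendental trace. It is not virtually solvable, because it maps onto a Zariski dense subgroup of $SL_2(\CC)$. By Theorem C this image is SQ-universal, and hence so is the given group.
\end{pf}

\subsection*{References}

\begin{itemize}
\item[{[A1]}] P. Abramenko: On finite and elementary generation of $SL_2(R)$, arXiv:0808.1095.
\item[{[A2]}] P. Abramenko: Non-elementary generation of $SL_2(R[1/\pi])$ and of $SL_2(F[t_1,t_1^{-1},t_2,t_2^{-1}])$, arXiv:2612.18728.
\item[{[B]}] H. Bass: Finitely generated subgroups of $GL_2$, in {\it The Smith Conjecture}, Academic Press, 1984, 127--136.
\item[{[BK]}] J. O. Button and R. P. Kropholler: Nonhyperbolic free-by-cyclic and one-relator groups, {\it New York J. Math.} {\bf 22} (2016), 755--774.
\item[{[BM]}] S. Bachmuth and H. Y. Mochizuki: $E_2\neq SL_2$ for most Laurent polynomial rings, {\it Amer. J. Math.} {\bf 104} (1982), 1181--1189.
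\item[{[BMS]}] H. Bass, J. Milnor and J.-P. Serre: Solution of the congruence subgroup problem for $SL_n$ $(n\geq3)$ and $Sp_{2n}$ $(n\geq2)$, {\it Publ. Math. IH\'ES} {\bf 33} (1967), 59--137.
\item[{[CS]}] M. Culler and P. B. Shalen: Varieties of group representations and splittings of $3$-manifolds, {\it Ann. of Math.} {\bf 117} (1983), 109--146.
\item[{[DGO]}] F. Dahmani, V. Guirardel and D. Osin: Hyperbolically embedded subgroups and rotating families in groups acting on hyperbolic spaces, {\it Mem. Amer. Math. Soc.} {\bf 245} (2017), no. 1156.
\item[{[FJ]}] M. D. Fried and M. Jarden: {\it Field Arithmetic}, third edition, Springer, 2008.
\item[{[GMV]}] F. Grunewald, J. Mennicke and L. Vaserstein: On the groups $SL_2(\ZZ[x])$ and $SL_2(k[x,y])$, {\it Israel J. Math.} {\bf 86} (1994), 157--193.
\item[{[GS]}] F. Grunewald and J. Schwermer: Free non-abelian quotients of $SL_2$ over orders of imaginary quadratic numberfields, {\it J. Algebra} {\bf 69} (1981), 298--304.
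\item[{[IS]}] V. Ionin and A. Semidetnov: An explicit non-elementary matrix over a bivariate Laurent polynomial ring, arXiv:2609.04275.
\item[{[KM]}] S. Krsti\'c and J. McCool: Free quotients of $SL_2(R[x])$, {\it Proc. Amer. Math. Soc.} {\bf 125} (1997), 1585--1588.
\item[{[L]}] S. Lang: Integral points on curves, {\it Publ. Math. IH\'ES} {\bf 6} (1960), 27--43.
\item[{[M1]}] A. W. Mason: Free quotients of congruence subgroups of $SL_2$ over a coordinate ring, {\it Math. Z.} {\bf 198} (1988), 39--51.
\item[{[M2]}] A. W. Mason: Free quotients of infinite rank of $GL_2$ over Dedekind domains, {\it Proc. Roy. Soc. Edinburgh Sect. A} {\bf 129} (1999), 77--84.
\item[{[MS]}] A. W. Mason and A. Schweizer: The cusp amplitudes and quasi-level of a congruence subgroup of $SL_2$ over any Dedekind domain, {\it Proc. London Math. Soc.} {\bf 105} (2012), 311--328. (Numbering as in the arXiv version.)
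\item[{[N]}] P. M. Neumann: The SQ-universality of some finitely presented groups, {\it J. Austral. Math. Soc.} {\bf 16} (1973), 1--6.
\item[{[P]}] A. Parreau: Immeubles affines: construction par les normes et \'etude des isom\'etries, {\it Contemp. Math.} {\bf 262} (2000), 263--302.
\item[{[Sch]}] P. E. Schupp: Embeddings into simple groups, {\it J. London Math. Soc.} {\bf 13} (1976), 90--94.
\item[{[Se1]}] J.-P. Serre: Le probl\`eme des groupes de congruence pour $SL_2$, {\it Ann. of Math.} {\bf 92} (1970), 489--527.
\item[{[Se2]}] J.-P. Serre: {\it Trees}, Springer, 1980.
\item[{[St]}] J. R. Stallings: Topology of finite graphs, {\it Invent. Math.} {\bf 71} (1983), 551--565.
\item[{[W]}] M. Wendt: Homology of $SL_2$ over function fields I: parabolic subcomplexes, arXiv:1404.5825.
\end{itemize}

\end{document}
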